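\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}

\title[Large solutions of the $Q$-curvature equation]{Large solutions of the constant $Q$-curvature equation on bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J30, 35B44, 35B09, 53C18}
\keywords{$Q$-curvature equation, Paneitz operator, Boundary blow-up, Gluing construction}

\begin{document}

\begin{abstract}
We prove that, on a bounded smooth domain of dimension $n>2m$, the constant positive $Q$-curvature equation of order $2m$ has a positive solution tending to infinity at the whole boundary if and only if $m$ is even. For even $m$, which includes the Paneitz equation, a $C^1$ boundary suffices, and such solutions approximate any given positive solution on compact subsets. We obtain them by gluing infinitely many spheres, arranged in layers that accumulate at the boundary. The main difficulties are to balance the spheres without losing positivity and to keep the layers from disturbing the interior. Both are handled by explicit auxiliary functions with poles outside the domain.
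\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of semilinear elliptic equations that become infinite on the boundary of a domain, called \emph{large solutions}, have been studied since the work of J. B. Keller \cite{Ke} and R. Osserman \cite{Os}. They entered conformal geometry with the following result.

\begin{theoremletter}[\cite{LN}]\label{thmA}
If $\Omega\subset\R^n$, $n\geq3$, is a bounded smooth domain, then $\Delta u=u^{\frac{n+2}{n-2}}$ has exactly one positive large solution in $\Omega$. The metric $u^{\frac4{n-2}}|dx|^2$ is complete and has constant scalar curvature.
\end{theoremletter}

We consider the existence of large solutions when the scalar curvature is replaced by the $Q$-curvature of order $2m$, see \cite{GJMS}. Let $n>2m$ and put
$$a=\frac{n-2m}{2},\qquad p=\frac{n+2m}{n-2m},\qquad \cc=\prod_{i=-m}^{m-1}(n+2i).$$
The $Q$-curvature of the metric $g=u^{2/a}|dx|^2$ is $a^{-1}u^{-p}(-\Delta)^mu$. For $m=2$ this is the fourth order curvature associated with the Paneitz operator. Given a bounded domain $\Omega\subset\R^n$, we write $d(x)=\operatorname{dist}(x,\partial\Omega)$ and study the problem
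\begin{equation}\label{Q}\tag{$\mathcal Q$}
\begin{cases}
(-\Delta)^mu=\cc\,u^p,\quad u>0\quad\text{in }\Omega,\\
u(x)\to\infty\quad\text{as }d(x)\to0.
\end{cases}
\end{equation}
The constant $\cc$ is chosen so that $(1+|x|^2)^{-a}$, which defines a round sphere, satisfies the equation.

When $m$ is even and $\Omega$ is a ball, a hyperbolic metric provides a solution of \eqref{Q}. H.-C. Grunau, M. Ould Ahmedou and W. Reichel showed that uniqueness fails.

\begin{theoremletter}[\cite{GOR}]
For $n\geq5$, hyperbolic space carries a continuum of complete, radially symmetric conformal metrics with the same constant fourth order $Q$-curvature.
\end{theoremletter}

Radial large solutions for general superlinear powers were analyzed in \cite{BGY,DLS}, and G. Li \cite{Li} found constant $Q$-curvature metrics conformal to small perturbations of the hyperbolic metric. Solutions that are singular on small sets were constructed in \cite{BR,HS}. These results rely on symmetry, on closeness to a model, or on the singular set having dimension less than $(n-4)/2$. The proof of Theorem~\ref{thmA} rests on the comparison principle, which is not available here, and to our knowledge the solvability of \eqref{Q} on a general domain has remained open even for $m=2$. We settle it for every order.

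\begin{theorem}\label{main1}
Let $m\geq1$ and $n>2m$, and let $\Omega\subset\R^n$ be a bounded domain with smooth boundary. Then \eqref{Q} has a smooth solution if and only if $m$ is even.
\end{theorem}

Nonexistence for odd $m$ is elementary. Existence follows from a more precise statement.

\begin{theorem}\label{main2}
Let $m$ be even, let $n>2m$, and let $\Omega\subset\R^n$ be a bounded domain of class $C^1$. There is $\gamma=\gamma(n,m,\Omega)>0$ with the following property. Let $u_*$ be a positive smooth solution of $(-\Delta)^mu_*=\cc\,u_*^p$ in a neighborhood of $\overline\Omega$, let $\Omega'\Subset\Omega$, and let $\delta>0$. Then \eqref{Q} has a solution $u\in C^\infty(\Omega)$ such that
$$|u-u_*|\leq\delta\quad\text{in }\Omega',\qquad u\geq c\,d^{-\gamma}\quad\text{in }\Omega,$$
for some $c>0$. Every neighborhood of a boundary point has infinite volume in the metric $u^{2/a}|dx|^2$.
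\end{theorem}

In particular, solutions of \eqref{Q} can be arbitrarily small on any compact subset of $\Omega$, in contrast with Theorem~\ref{thmA}. Two limitations should be stated. First, the exponent $\gamma$ is small and our metrics are \emph{not complete} (Remark~\ref{incomplete}). We do not decide whether every smooth domain carries a complete conformal metric of constant $Q$-curvature. Second, the proof requires the conformal exponent $p$.

The construction has three parts: an interior problem near each sphere, an exterior problem in the rest of $\Omega$, and a gluing step that couples them. Seen from a distance, a very small sphere is a positive point source for $(-\Delta)^m$. For even $m$, a layer of such sources at depth $r$ can be completed by poles outside $\Omega$ so that its average field is a positive multiple of $(r-d)_+^{2m-1}$. This field vanishes inside the layer and is positive on $\partial\Omega$. Each of our layers multiplies the boundary values by at least a fixed factor $1+\theta$, and we use layers at all the depths of a geometric sequence.

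There are two main difficulties. The Pohozaev identities force the rest of the solution to vanish to first order at the center of each sphere, while the solution must stay positive. We create such zeros with functions of the form $t\Phi$, where $\Phi$ is harmonic and $t$ is the normal coordinate. These vanish on the tangent plane of $\partial\Omega$, so they do not spoil the gain there. The other difficulty is that the total strength of the sources in one layer is of order $r^{1-2m}$. We cancel the far field of each source up to order $|x|^{-n}$, which is summable over a hypersurface.

Several ingredients have precedents. Gluing infinitely many spheres goes back to R. Schoen \cite{Sc}. The splitting into inner and outer equations for many bubbles follows \cite{dPMPP}, and local Pohozaev identities were used to remove Lagrange multipliers in \cite{PWY}. Explicit auxiliary functions supply missing parameters in the fourth order gluing construction of \cite{ACORS}. The constraint that a Pohozaev identity imposes on the regular part of a solution is familiar from blow-up analysis, see \cite{LX}. Concentration on the zero set of a biharmonic function occurs for the Liouville equation in dimension four \cite{ARS}.

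In Section~\ref{sec:model} we construct the model solutions. Sections~\ref{sec:interior} and \ref{sec:exterior} treat the interior and exterior problems, and in Section~\ref{sec:gluing} we solve the coupled system by a fixed point argument. The theorems are proved in Section~\ref{sec:proof}. Until the last subsection $m$ is even, so $(-\Delta)^m=\Delta^m$. Note that $a\geq1/2$ and $p-1=2m/a$.

\section{Model solutions in the half-space}\label{sec:model}

In this section we build a point source with positive boundary values, and the auxiliary functions that will balance it. Write $y=(y',t)\in\R^{n-1}\times\R$ and $e=(0,1)$. Let $\Gamma(y)=|y|^{2m-n}$, and let $\varkappa>0$ be the constant with $\Delta^m(\varkappa\Gamma)=\delta_0$. The auxiliary poles lie at $-e$ and $-ne$, so we set
$$E=\{|y+e|\geq\tfrac12,\ |y+ne|\geq\tfrac12\},\qquad E_\rho=\{y\in E:|y-e|\geq\rho\}.$$
For $E'\subset E$ we use the norms
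$$\|f\|_{k,E'}=\sum_{i=0}^k\sup_{E'}\,(1+|y|)^{n+i}|\nabla^if|.$$

\subsection{A point source}
Let $T(y,\cdot)$ be the Taylor polynomial of degree $2m-1$ of $z\mapsto\Gamma(y-z)$ at $z=-e$. For a finite signed measure $\mu$ on $\overline B_{1/2}(e)$ define
$$K\mu(y)=\int\big(\Gamma(y-z)-T(y,z)\big)\,d\mu(z),\qquad[\mu]=|\mu(\R^n)|+\int|z-e|\,d|\mu|(z).$$
Then $K\mu-\Gamma*\mu$ is a linear combination of derivatives of $\Gamma(\cdot+e)$, so it is annihilated by $\Delta^m$ away from $-e$. By Taylor's formula, $\nabla_y^i(\Gamma(y-z)-T(y,z))$ and its $z$-gradient are $O((1+|y|)^{-n-i})$ for $y\in E_{3/4}$ and $z\in\overline B_{1/2}(e)$. Since $|\int\varphi\,d\mu|\leq\|\varphi\|_{C^1}[\mu]$, we obtain
\begin{equation}\label{Kest}
\|K\mu\|_{3,E_{3/4}}+\|K\mu-\Gamma*\mu\|_{C^3(E)}\leq C[\mu].
\end{equation}

\begin{lemma}\label{source}
There is a function $H$, harmonic in $\R^n\setminus\{-e\}$ and with $\|H\|_{3,E}<\infty$, such that $w=K\delta_e+H$ satisfies
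$$w(y',0)=b\,(1+|y'|^2)^{-n/2}$$
for a constant $b>0$.
\end{lemma}

\begin{proof}
Put $\varrho=(1+|y'|^2)^{1/2}$. The function $T(y,e)$ is a combination of the derivatives $\partial_t^k\Gamma(y+e)$. Hence the restriction of $K\delta_e$ to $\{t=0\}$ is a finite combination of the powers $\varrho^{2m-n-2i}$, $i\geq0$. By \eqref{Kest}, only the powers $\varrho^{-n-2i}$, $i\geq0$, can occur.

The function $\Pi=(t+1)|y+e|^{-n}$ is harmonic away from $-e$. The restriction of $\partial_t^l\Pi$ to $\{t=0\}$ is a combination of $\varrho^{-n},\dots,\varrho^{-n-2l}$ in which the last coefficient is not zero. So there is a combination $H$ of the functions $\partial_t^l\Pi$, $l\geq1$, for which $w(y',0)=b\varrho^{-n}$ with some $b\in\R$. By homogeneity, $\|H\|_{3,E}<\infty$.

To find the sign of $b$, let $\overline w(t)=\int w(y',t)\,dy'$ for $t>-1$. Since $w=O(|y|^{-n})$, this function tends to zero as $t\to\infty$. Integrating $\Delta^mw=\varkappa^{-1}\delta_e$ in $y'$ gives $\overline w^{(2m)}=\varkappa^{-1}\delta_1$. Therefore
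$$\overline w(t)=\frac{(1-t)_+^{2m-1}}{\varkappa\,(2m-1)!},$$
and $\overline w(0)>0$ gives $b>0$.
\end{proof}

\subsection{Auxiliary functions}

\begin{lemma}\label{aux}
There are functions $\zeta_0,\dots,\zeta_n$, biharmonic in $\R^n\setminus\{-ne\}$, and constants $c_0,\sigma_0>0$ such that:
\begin{enumerate}
\item[(a)] $\zeta_k=0$ on $\{t=0\}$ and $\|\zeta_k\|_{3,E}<\infty$ for each $k$;
\item[(b)] for $\xi\in\R^{n+1}$, the function $\xi\cdot\zeta=\sum_k\xi_k\zeta_k$ has value $\xi_0$ and gradient $(\xi_1,\dots,\xi_n)$ at $e$;
\item[(c)] $1-\zeta_0\geq c_0\min\{1,|y-e|^2\}$ on $\{t\geq-\sigma_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be the multiple of $\partial_t^2\big((t+n)|y+ne|^{-n}\big)$ with $\Phi(e)=1$. It is harmonic and homogeneous of degree $-n-1$ about $-ne$. By the Fourier representation of the Poisson kernel, for $t>-n$ we have
$$\Phi(y',t)=c\int_{\R^{n-1}}|\varsigma|^2e^{-(t+n)|\varsigma|}\cos(\varsigma\cdot y')\,d\varsigma,\qquad\Phi(0,t)=\Big(\frac{n+1}{t+n}\Big)^{n+1},$$
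with $c>0$. Thus $|\Phi(y',t)|<\Phi(0,t)$ for $y'\neq0$, and the Hessian of $\Phi$ in $y'$ is negative definite at $y'=0$.

Put $\zeta_0=t\Phi$. On $t\geq0$, the function $t\Phi(0,t)$ attains its maximum $1$ only at $t=1$, where its second derivative is negative. The mixed second derivatives of $\zeta_0$ vanish on the axis $y'=0$. Hence $e$ is the only maximum point of $\zeta_0$ in $\{t\geq0\}$, and it is nondegenerate. Moreover, $\zeta_0$ tends to zero at infinity, and $|\zeta_0|\leq1/2$ in a thin strip $\{|t|\leq\sigma_0\}$. This proves (c).

The functions $\zeta_0$ and $t\,\partial_k\Phi$, $1\leq k\leq n$, are biharmonic and satisfy (a). For $k<n$, the gradient of $t\,\partial_k\Phi$ at $e$ is a nonzero multiple of the $k$-th coordinate vector. On the axis, $t\,\partial_t\Phi=-(n+1)\zeta_0/(t+n)$, so the gradient of $t\,\partial_t\Phi$ at $e$ is $e/(n+1)$. As $\zeta_0(e)=1$ and $\nabla\zeta_0(e)=0$, suitable linear combinations $\zeta_1,\dots,\zeta_n$ satisfy (b).
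\end{proof}

\section{Interior problem}\label{sec:interior}

Here we replace the pole of $\Gamma$ by a small sphere lying in a given background function $V$. Let $D=B_{1/2}(0)$, and fix $\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/4}(0)$. Put
$$\langle z\rangle=(1+|z|^2)^{1/2},\qquad U=\langle z\rangle^{-2a},\qquad\mathcal Gf=\varkappa\,\Gamma*f.$$
Then $U^p=\langle z\rangle^{-n-2m}$ and $U=\mathcal G(\cc U^p)$. Comparing both sides at infinity gives $\varkappa\cc\int U^p=1$. Let
$$X_0=z\cdot\nabla+a,\qquad X_k=\partial_k\quad(1\leq k\leq n),\qquad Z_k=X_kU.$$
We use the nondegeneracy theorem of \cite{BWW}: the solutions of $\Delta^m\phi=p\cc U^{p-1}\phi$ in $\mathcal D^{m,2}(\R^n)$ are exactly the linear combinations of $Z_0,\dots,Z_n$.

\subsection{Linear analysis}
Consider the spaces of continuous functions on $\R^n$ for which the following norms are finite:
$$\|\phi\|_*=\sup U^{-1}|\phi|,\qquad\|f\|_{**}=\sup\langle z\rangle^{n+2m-1}|f|.$$
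We have $\|\mathcal Gf\|_*+\|\nabla\mathcal Gf\|_{L^\infty}\leq C\|f\|_{**}$.

\begin{lemma}\label{linint}
There is a linear map $f\mapsto(\phi,\beta)$, with $\beta\in\R^{n+1}$, such that
$$\phi=\mathcal G\Big(p\cc U^{p-1}\phi+f+\sum_k\beta_k\chi Z_k\Big),\qquad\|\phi\|_*+|\beta|\leq C\|f\|_{**}.$$
\end{lemma}

\begin{proof}
The operator $\mathcal A\phi=\mathcal G(p\cc U^{p-1}\phi)$ is compact in the norm $\|\cdot\|_*$. Indeed, cutting off $U^{p-1}$ outside $B_R$ changes it by $O(1/R)$ in operator norm. For bounded sources $f$ supported in a fixed ball, the functions $U^{-1}\mathcal Gf$ are equicontinuous and converge at infinity at a uniform rate.

Elements of the kernel of $I-\mathcal A$ have finite energy, so this kernel is spanned by the $Z_k$. The $n+1$ functionals $\phi\mapsto\int U^{p-1}Z_k\phi$ are independent and vanish on the range. Since the index is zero, they characterize the range. Hence $\mathcal Gf$ lies in the range if and only if $\int Z_kf=0$ for all $k$. The matrix $(\int\chi Z_kZ_l)$ is invertible, so there is a unique $\beta$ for which $f+\sum_k\beta_k\chi Z_k$ satisfies these conditions. We then invert $I-\mathcal A$ on a complement of its kernel.
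\end{proof}

\subsection{Nonlinear analysis}
Let $U_\eps(y)=(\eps^2+|y|^2)^{-a}$.

\begin{proposition}\label{inner}
For each $N>0$ there are $\eps_N,C_N>0$ with the following property. To each $\eps\in(0,\eps_N]$ and $V\in C^2(\overline D)$ with $\|V\|_{C^2}\leq N$ one can associate $F\in C_c(D)$ and $\mathcal P=\mathcal P(\eps,V)\in\R^{n+1}$, depending continuously on $(\eps,V)$, such that $v=\Gamma*F$ satisfies:
\begin{enumerate}
\item[(a)] $|v-U_\eps|\leq C_N\eps\,U_\eps$ in $\R^n$, and $|\int F-1|+\int|y||F|\leq C_N\eps$;
\item[(b)] $|\mathcal P-(V(0),\nabla V(0))|\leq C_N\eps$;
\item[(c)] if $\mathcal P=0$, then $\Delta^mv=\cc\,\eps^{2m}\chi\,|v+V|^p$ in $\R^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $N$. Put $y=\eps z$, $\chi_\eps(z)=\chi(\eps z)$ and $\widetilde V(z)=\eps^{2a}V(\eps z)$. On the support of $\chi_\eps$ we have $\eps\langle z\rangle\leq1$. Since $2a\geq1$, it follows that
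\begin{equation}\label{Vsmall}
|\widetilde V|\leq N\eps\langle z\rangle\,U\leq NU\quad\text{on }\operatorname{supp}\chi_\eps.
\end{equation}
We solve
\begin{equation}\label{projected}
U+\phi=\mathcal G\widetilde F,\qquad\widetilde F=\cc\,\chi_\eps|U+\phi+\widetilde V|^p+\sum_k\beta_k\chi Z_k.
\end{equation}
This is the equation of Lemma~\ref{linint} with $f=\cc\,\mathcal N(\phi)$, where
$$\mathcal N(\phi)=\chi_\eps|U+\phi+\widetilde V|^p-U^p-pU^{p-1}\phi.$$

Let $\vartheta=\min\{1,p-1\}$ and $\|\phi\|_*\leq1$. Where $\eps|z|\leq1/4$, \eqref{Vsmall} gives
$$|\mathcal N(0)|\leq C\eps\langle z\rangle U^p,\qquad|\partial_\phi\mathcal N|\leq CU^{p-1}\big(\|\phi\|_*+\eps\langle z\rangle\big)^\vartheta.$$
Where $\eps|z|\geq1/4$, we have $|\mathcal N(0)|\leq CU^p$, $|\partial_\phi\mathcal N|\leq CU^{p-1}$ and $\langle z\rangle^{-1}\leq4\eps$. Therefore
$$\|\mathcal N(0)\|_{**}\leq C\eps,\qquad\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_{**}\leq C\big(\|\phi_1\|_*+\|\phi_2\|_*+\eps\big)^\vartheta\|\phi_1-\phi_2\|_*.$$
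For small $\eps$, the contraction principle gives a solution of \eqref{projected} that depends continuously on $(\eps,V)$ and satisfies
\begin{equation}\label{phiest}
\|\phi\|_*+\|\nabla\phi\|_{L^\infty}+|\beta|+\|\widetilde F-\cc U^p\|_{**}\leq C\eps.
\end{equation}
Set $F(y)=\varkappa\,\eps^{-n}\widetilde F(y/\eps)$, so that $v(y)=\eps^{-2a}(U+\phi)(y/\eps)$. Then (a) follows from \eqref{phiest}, because $\varkappa\cc\int U^p=1$ and $|z|\langle z\rangle^{1-n-2m}$ is integrable.

Now write $\widetilde v=U+\phi$ and $h=\widetilde v+\widetilde V$, and define
$$J_k=-\varkappa\cc\int\chi_\eps|h|^pX_k\widetilde v,\qquad\mathcal P=\big(a^{-1}\eps^{-2a}J_0,\ \eps^{-2a-1}J_1,\dots,\eps^{-2a-1}J_n\big).$$
Since $\Gamma$ is even and homogeneous of degree $-2a$, the kernel $X_k\Gamma(z-z')$, with $X_k$ acting on $z$, is antisymmetric in $(z,z')$. Thus $\int\widetilde FX_k\widetilde v=0$, that is,
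$$J_k=\varkappa\sum_l\beta_l\int\chi Z_lX_k\widetilde v.$$
By \eqref{phiest}, the matrix on the right is close to $(\int\chi Z_lZ_k)$ and so is invertible. Hence $\mathcal P=0$ implies $\beta=0$, and rescaling \eqref{projected} gives (c).

To prove (b), write $X_k\widetilde v=X_kh-X_k\widetilde V$. Using $n/(p+1)=a$ and integrating by parts, we get
$$\int\chi_\eps|h|^pX_0h=-\frac1{p+1}\int|h|^ph\;z\cdot\nabla\chi_\eps,\qquad\int\chi_\eps|h|^p\partial_kh=-\frac1{p+1}\int|h|^ph\,\partial_k\chi_\eps.$$
These terms are $O(\eps^n)$ and $O(\eps^{n+1})$ respectively, since $|h|^{p+1}\leq C\eps^{2n}$ on the support of $\nabla\chi_\eps$. On the other hand,
$$X_0\widetilde V=\eps^{2a}\big(aV(0)+O(\eps|z|)\big),\qquad\partial_k\widetilde V=\eps^{2a+1}\big(\partial_kV(0)+O(\eps|z|)\big).$$
By \eqref{phiest}, the function $\varkappa\cc\,\chi_\eps|h|^p$ has integral $1+O(\eps)$ and bounded first moment. As $n-2a=2m$, this proves (b).
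\end{proof}

With $F$ and $v$ as above, we define the smoothed source
$$\omega=K\big(F(\cdot-e)\big)+H.$$
It satisfies $\Delta^m\omega=\Delta^mv(\cdot-e)$ in $E$. Apply \eqref{Kest} to $\mu=F(\cdot-e)-\delta_e$, and use Proposition~\ref{inner}(a), which also controls $v-\Gamma$ where $1/4\leq|y|\leq3/4$. After enlarging $C_N$, we obtain
\begin{equation}\label{omega}
\|\omega-w\|_{3,E_{3/4}}+\|\omega-w\|_{0,E_{1/4}}\leq C_N\eps,\qquad\|\omega-v(\cdot-e)\|_{C^3(E)}\leq C+C_N\eps,
\end{equation}
where $C$ depends only on $n$ and $m$.

\section{Exterior problem}\label{sec:exterior}

From now on $\Omega$ and $u_*$ are as in Theorem~\ref{main2}. We fix an open ball $B\supset\overline\Omega$ and the exponents
$$s=2n,\qquad\tau=\frac1{4np}.$$
Then $W^{2m,s}(B)\subset C^{3,1/2}(\overline B)$, $\tau ps=1/2$ and $\tau<1/4<a$.

\subsection{Linear analysis}
No boundary condition is imposed on $\partial\Omega$, so we need no nondegeneracy hypothesis on $u_*$.

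\begin{lemma}\label{linext}
There is a bounded linear operator $S:L^s(\Omega)\to W^{2m,s}(B)$ such that $(\Delta^m-p\cc\,u_*^{p-1})Sf=f$ in $\Omega$.
\end{lemma}

\begin{proof}
Consider $\Delta^m-p\cc\,u_*^{p-1}\mathbf 1_\Omega$ on $B$ with Dirichlet conditions. It is a formally self-adjoint Fredholm operator from $W^{2m,s}\cap W_0^{m,s}$ to $L^s$, and its range is the annihilator of its kernel $\mathscr N$, see \cite{GGS}.

If $\phi\in\mathscr N$, the vector $\boldsymbol\phi=(\phi,\Delta\phi,\dots,\Delta^{m-1}\phi)$ satisfies $|\Delta\boldsymbol\phi|\leq C|\boldsymbol\phi|$. By unique continuation \cite{Ar}, it cannot vanish on an open set unless $\phi=0$. So restriction to $B\setminus\overline\Omega$ is injective on $\mathscr N$. Consequently each $f\in L^s(\Omega)$ has a unique extension to $B$ that is orthogonal to $\mathscr N$ and agrees outside $\overline\Omega$ with an element of $\mathscr N$. We solve the Dirichlet problem for this extension.
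\end{proof}

\subsection{Boundary layers}
There are three small parameters, fixed in the following order. The first, $\eta$, depends only on $n,m,\Omega$, and we put
$$\lambda=\eta^2,\qquad\Lambda=\eta^{-4},\qquad M=\eta^{-8}.$$
The second, $\kappa$, may also depend on $u_*$. The last is the depth $r$ of the first layer. Constants $C$ and $C_1$ depend only on $n,m,\Omega$, and in particular \emph{not} on $\eta$. We write $o(1)$ for quantities that tend to zero as $r\to0$, with $\eta$, $\kappa$ and $u_*$ fixed, uniformly in all other data.

Let $r_j=M^{1-j}r$ for $j\geq0$. For $j\geq1$ choose a maximal $\Lambda r_j$-separated set $\{q_\alpha\}_{\alpha\in I_j}$ in $\partial\Omega$. For $\alpha\in I_j$ let $O_\alpha$ be a rotation taking the inner unit normal at $q_\alpha$ to $e$, and set
$$y_\alpha(x)=r_j^{-1}O_\alpha(x-q_\alpha),\qquad B_\alpha=\{|y_\alpha-e|\leq\tfrac12\},\qquad\chi_\alpha=\chi(y_\alpha-e).$$
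Since $\partial\Omega$ is $C^1$, on any fixed ball the domain $y_\alpha(\Omega)$ differs from $\{t>0\}$ only inside a strip $\{|t|\leq o(1)\}$. For small $r$ and $\alpha\in I_j$, this has the following consequences:
\begin{itemize}
\item $y_\alpha(x)\in E$ whenever $x\in\overline\Omega$ or $d(x)\leq r_j/8$;
\item $|y_\alpha(x)-e|\leq3/4$ implies $x\in\Omega$ and $r_j/8<d(x)<2r_j$;
\item $|x-q_\alpha|\leq4d(x)$ on $B_\alpha$.
\end{itemize}
In particular, the balls $B_\alpha$ are pairwise disjoint. For any $x$, at most $C(1+\ell)^{n-1}$ indices $\alpha\in I_j$ satisfy $|y_\alpha(x)|\leq\ell$. Summing over dyadic shells gives
\begin{equation}\label{sum}
\sum_{\alpha\in I_j,\ |y_\alpha(x)|\geq\ell}(1+|y_\alpha(x)|)^{\frac12-n}\leq C(1+\ell)^{-1/2}\qquad\text{for all }\ell\geq0.
\end{equation}

Our unknowns form the set $\mathscr K$ of all $(\psi,(\xi_\alpha),(V_\alpha))$, with $\alpha\in\bigcup_jI_j$, such that
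$$\|\psi\|_{W^{2m,s}(B)}\leq\kappa,\qquad\xi_\alpha\in\R^{n+1},\quad|\xi_\alpha|\leq\eta,\qquad\|V_\alpha\|_{C^{2,1}(\overline D)}\leq\eta^{-3}.$$
Given a point of $\mathscr K$, put $u_0=u_*+\psi$. We take $\kappa$ so small that $u_0\geq\frac12\min_{\overline\Omega}u_*$ on $\overline\Omega$. As $u_0$ is bounded in $C^3$ near $\overline\Omega$, for small $r$ we have
\begin{equation}\label{base}
u_0(x')\leq2u_0(x)\Big(1+\frac{|x-x'|}r\Big)^{1/4}\qquad\text{for }x,x'\in\overline\Omega.
\end{equation}

The layers are defined recursively. Suppose that $u_{j-1}$ is known. For $\alpha\in I_j$ set
$$A_\alpha=u_{j-1}(q_\alpha),\qquad\eps_\alpha=r_j(\lambda A_\alpha)^{1/a}.$$
Let $v_\alpha$ and $\omega_\alpha$ be the functions associated with $(\eps_\alpha,V_\alpha)$ in Section~\ref{sec:interior}, with $N=\eta^{-3}$. Define
$$W_\alpha=-\zeta_0+\xi_\alpha\cdot\zeta+\lambda\omega_\alpha,\qquad L_j=\sum_{\alpha\in I_j}A_\alpha\,W_\alpha\circ y_\alpha,\qquad u_j=u_{j-1}+L_j.$$

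\begin{lemma}\label{layers}
There is $C_1$ such that, if $\eta$ is small, there is $\theta=\theta(n,m,\Omega,\eta)>0$ with the following property. For small $r$ all the layers are well defined, $\eps_\alpha=o(1)$, and the following statements hold for $j\geq1$ and $q,q'\in\partial\Omega$.
\begin{enumerate}
\item[(i)] $u_{j-1}(q')\leq2u_{j-1}(q)\,(1+|q-q'|/r_j)^{1/2}$.
\item[(ii)] Suppose that $x\in\overline\Omega$ or $d(x)\leq r_j/8$, and that $|x-q|\leq4d(x)+r_j$. Then, for $0\leq k\leq3$ and $\ell\geq0$,
$$(r_j+d(x))^k\sum_\alpha A_\alpha\big|\nabla^k(W_\alpha\circ y_\alpha)(x)\big|\leq C_1u_{j-1}(q)\Big(1+\max\Big\{\ell,\frac{d(x)}{r_j}\Big\}\Big)^{-1/2}.$$
The sum is over those $\alpha\in I_j$ with $|y_\alpha(x)|\geq\ell$ and $|y_\alpha(x)-e|\geq3/4$. When $k=0$, the number $3/4$ may be replaced by $1/4$.
\item[(iii)] $(1+\theta)u_{j-1}\leq u_j\leq(1+C_1)u_{j-1}$ on $\partial\Omega$.
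\item[(iv)] $r_j^k|\nabla^ku_j|\leq(1+2C_1)u_j(q)$ in $B_{r_j/8}(q)$ for $1\leq k\leq3$. This also holds for $j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constant $C_1$ is determined in the proof of (ii) and does not depend on $\eta$. We may therefore assume that
\begin{equation}\label{Mlarge}
1+C_1\leq M^\tau,\qquad8(1+C_1)^2\leq M^{1/2}.
\end{equation}
For small $r$, (iv) holds with $j=0$, and (i) holds with $j=1$ by \eqref{base}. We argue by induction, assuming (i) at stage $j$ and all four statements at the earlier stages.

By (iii) and \eqref{Mlarge}, we have $0<A_\alpha\leq M^{\tau(j-1)}\max u_0$ for $\alpha\in I_j$. Since $\tau<a$, this gives $\eps_\alpha\leq r(\max u_0)^{1/a}$. So Proposition~\ref{inner} applies, and we may assume $C_N\eps_\alpha\leq1$. By Lemma~\ref{aux} and \eqref{omega},
$$\|W_\alpha\|_{3,E_{3/4}}+\|W_\alpha\|_{0,E_{1/4}}\leq C.$$

\emph{Proof of} (ii). Since $d(x)\leq|x-q_\alpha|$, we have $|y_\alpha(x)|\geq d(x)/r_j$ and $1+|q_\alpha-q|/r_j\leq5(1+|y_\alpha(x)|)$. By (i), $A_\alpha\leq Cu_{j-1}(q)(1+|y_\alpha(x)|)^{1/2}$. The claim now follows from the bound on $W_\alpha$ and \eqref{sum}.

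\emph{Proof of} (iii). The upper bound is a special case of (ii). For the lower bound, define $\theta$ by
$$3\theta=\tfrac12\lambda b\,(1+\Lambda^2)^{-n/2}(1+\Lambda)^{-1/2},$$
and fix $\ell_0>\Lambda$ with $C_1(1+\ell_0)^{-1/2}\leq\theta$. By (ii), the terms of $L_j(q)$ with $|y_\alpha(q)|\geq\ell_0$ contribute at least $-\theta u_{j-1}(q)$.

The number of remaining terms is bounded in terms of $\ell_0$, and so are their ratios $A_\alpha/u_{j-1}(q)$. For these terms the last coordinate of $y_\alpha(q)$ is $o(1)$. Lemma~\ref{source}, Lemma~\ref{aux}(a) and \eqref{omega} then give
$$W_\alpha(y_\alpha(q))=\lambda b\,(1+|y_\alpha(q)|^2)^{-n/2}+o(1).$$
By maximality of the separated set, some $\alpha\in I_j$ has $|y_\alpha(q)|\leq\Lambda$. For this index, (i) gives $A_\alpha\geq\frac12(1+\Lambda)^{-1/2}u_{j-1}(q)$. Hence $L_j(q)\geq(2\theta-o(1))u_{j-1}(q)\geq\theta u_{j-1}(q)$.

\emph{Proof of} (iv). In $B_{r_j/8}(q)$ we have $r_j^k|\nabla^ku_0|\leq u_0(q)$ for small $r$. For $1\leq i\leq j$, (ii) gives $r_j^k|\nabla^kL_i|\leq C_1M^{i-j}u_{i-1}(q)$ there. We add these bounds and use that $u_i(q)$ increases with $i$.

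\emph{Proof of} (i) \emph{at stage $j+1$}. Let $\rho=|q-q'|$. If $\rho\leq M^{1/2}r_{j+1}=M^{-1/2}r_j$, then $u_j(q')\leq2u_j(q)$ by (iv) and \eqref{Mlarge}. Otherwise $1+\rho/r_j\leq2M^{-1/2}\rho/r_{j+1}$. Then (iii), (i) and \eqref{Mlarge} give
$$u_j(q')\leq2(1+C_1)\,u_j(q)\,(1+\rho/r_j)^{1/2}\leq2u_j(q)\,(\rho/r_{j+1})^{1/2}.$$
This completes the induction.
\end{proof}

\section{Gluing procedure}\label{sec:gluing}

We now add up all the layers and write the equation as a fixed point problem on $\mathscr K$. Put
$$u=u_0+\sum_{j\geq1}L_j\quad\text{in }\Omega.$$
We divide $\Omega$ into the zones
$$\Omega_0=\{d>M^{1/2}r_1\},\qquad\Omega_j=\{M^{1/2}r_{j+1}<d\leq M^{1/2}r_j\}\quad(j\geq1).$$
For $\alpha\in I_j$ we have $B_\alpha\subset\Omega_j$. Let $x\in\Omega_j$ with $j\geq0$, and let $q\in\partial\Omega$ satisfy $|x-q|\leq4d(x)$. By Lemma~\ref{layers}(ii),(iii) and \eqref{Mlarge}, the finer layers satisfy, for $0\leq k\leq3$,
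\begin{equation}\label{tail}
\sum_{i>j}d(x)^k|\nabla^kL_i(x)|\leq2C_1u_j(q)\Big(\frac{r_{j+1}}{d(x)}\Big)^{1/2}\leq C\eta^2u_j(q).
\end{equation}
So the series converges locally uniformly in $\Omega$, uniformly with respect to the point of $\mathscr K$.

\subsection{Matching near the spheres}
For $\alpha\in I_j$ define $\widehat V_\alpha$ on $\overline D$ by
\begin{equation}\label{Vhat}
u=\lambda A_\alpha\,(v_\alpha+\widehat V_\alpha)(y_\alpha-e)\quad\text{in }B_\alpha.
\end{equation}

\begin{lemma}\label{match}
For $y\in\overline B_{1/2}(e)$ we have
$$\lambda\widehat V_\alpha(y-e)=1-\zeta_0(y)+\xi_\alpha\cdot\zeta(y)+R_\alpha(y),\qquad\|R_\alpha\|_{C^3}\leq C\eta^2.$$
\end{lemma}

\begin{proof}
The remainder consists of four parts, which we estimate in $C^3$ in the variable $y=y_\alpha$.
\begin{itemize}
\item The function $u_{j-1}/A_\alpha-1$ is $O(M^{-1})$, by Lemma~\ref{layers}(iv) at stage $j-1$.
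\item The function $\lambda(\omega_\alpha-v_\alpha(\cdot-e))$ is $O(\lambda)$, by \eqref{omega}.
\item The other terms of $L_j/A_\alpha$ add up to $O(\Lambda^{-1/2})$, by Lemma~\ref{layers}(ii) with $q=q_\alpha$ and $\ell=\Lambda-2$.
\item The sum $\sum_{i>j}L_i/A_\alpha$ is $O(\eta^2)$, by \eqref{tail} with $q=q_\alpha$ and Lemma~\ref{layers}(iii).\qedhere
\end{itemize}
\end{proof}

In particular, $\|\widehat V_\alpha\|_{C^{2,1}}\leq C\eta^{-2}\leq\eta^{-3}$ for small $\eta$. We may therefore define
$$\widehat\xi_\alpha=\xi_\alpha-\lambda\,\mathcal P(\eps_\alpha,\widehat V_\alpha).$$
The function $1-\zeta_0$ and its gradient vanish at $e$. By Lemma~\ref{match}, Lemma~\ref{aux}(b) and Proposition~\ref{inner}(b),
\begin{equation}\label{xihat}
|\widehat\xi_\alpha|\leq C\eta^2+o(1)\leq\eta.
\end{equation}

\subsection{Fixed point argument}
Let $\chi_*=\sum_\alpha\chi_\alpha$ and define
$$\widehat\psi=\cc\,S\big((1-\chi_*)|u|^p-u_*^p-pu_*^{p-1}\psi\big).$$

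\begin{proposition}\label{fixed}
If $\eta$, $\kappa$ and $r$ are small, in this order, then the map
$$(\psi,(\xi_\alpha),(V_\alpha))\longmapsto(\widehat\psi,(\widehat\xi_\alpha),(\widehat V_\alpha))$$
has a fixed point in $\mathscr K$. The corresponding function $u$ satisfies $\Delta^mu=\cc|u|^p$ in $\Omega$.
\end{proposition}

\begin{proof}
Let $C_*$ denote constants that may depend on $u_*$ and $\eta$, but not on $\kappa$ or $r$. On $\partial\Omega$ we have $u_{j-1}\leq C_*(r/r_j)^\tau$. Where $\chi_*\neq1$, Lemma~\ref{layers}(ii) with $k=0$ applies to every index, and it gives
\begin{equation}\label{upper}
|u-u_0|\leq C_*\Big(\frac rd\Big)^\tau\sum_{j\geq1}\Big(\frac d{r_j}\Big)^\tau\Big(1+\frac d{r_j}\Big)^{-1/2}\leq C_*\Big(\frac rd\Big)^\tau.
\end{equation}
Write the argument of $S$ as
$$(1-\chi_*)(|u|^p-u_0^p)-\chi_*u_0^p+(u_0^p-u_*^p-pu_*^{p-1}\psi).$$
Since $\tau ps<1$, the function $d^{-\tau p}$ belongs to $L^s(\Omega)$. By \eqref{upper}, the first term is $o(1)$ in $L^s(\Omega)$. So is the second, which is bounded and supported in $\{d\leq2r\}$. The third is at most $C_*\kappa^2$. Hence
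$$\|\widehat\psi\|_{W^{2m,s}(B)}\leq C_*\kappa^2+o(1)\leq\kappa.$$
Together with Lemma~\ref{match} and \eqref{xihat}, this shows that the map sends $\mathscr K$ into itself.

Give $\mathscr K$ the product topology, using the $C^3(\overline B)$ norm for $\psi$ and the $C^2(\overline D)$ norm for each $V_\alpha$. Then $\mathscr K$ is a compact convex subset of a Fr\'echet space. By induction on $j$ and Proposition~\ref{inner}, the quantities $A_\alpha$, $\eps_\alpha$, $v_\alpha$ and $\omega_\alpha$ depend continuously on finitely many coordinates. By \eqref{tail}, $u$ depends continuously on the point of $\mathscr K$ in the topology of locally uniform convergence.

It follows that each $\widehat V_\alpha$ is continuous in $C^0$, hence in $C^2$ because of the $C^{2,1}$ bound. Then $\widehat\xi_\alpha$ is continuous as well. Finally, $\widehat\psi$ is continuous by \eqref{upper} and dominated convergence. The Schauder--Tychonoff theorem provides a fixed point.

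At a fixed point, $\widehat V_\alpha=V_\alpha$ and $\mathcal P(\eps_\alpha,V_\alpha)=0$ for every $\alpha$. The auxiliary poles lie outside $\overline\Omega$, and $\eps_\alpha^{2m}=r_j^{2m}(\lambda A_\alpha)^{p-1}$ for $\alpha\in I_j$. Thus Proposition~\ref{inner}(c) and \eqref{Vhat} give
$$\Delta^m(A_\alpha W_\alpha\circ y_\alpha)=\cc\,\chi_\alpha|u|^p\quad\text{in }\Omega.$$
The identity $\widehat\psi=\psi$ says that $\Delta^mu_0=\cc(1-\chi_*)|u|^p$ in $\Omega$. Adding these equations finishes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Even order}
It remains to show that the function we have constructed is positive and tends to infinity.

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $u$ be given by Proposition~\ref{fixed}. We estimate it from below in three regions. In each case $q$ denotes a boundary point nearest to $x$.

\medskip
\noindent{\bf Case 1:} $x\in B_\alpha$ with $\alpha\in I_j$. Since $\mathcal P(\eps_\alpha,V_\alpha)=0$, Proposition~\ref{inner}(b) gives $|V_\alpha(0)|+|\nabla V_\alpha(0)|=o(1)$. By Lemma~\ref{match}, the function $\lambda V_\alpha(\cdot-e)-(1-\zeta_0)$ has $C^2$ norm at most $C\eta$, and its value and gradient at $e$ are $o(1)$. Lemma~\ref{aux}(c) then gives
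$$\lambda V_\alpha(y-e)\geq(c_0-C\eta)|y-e|^2-o(1)\geq-o(1).$$
On $D$ we have $v_\alpha\geq\frac12U_{\eps_\alpha}$ and $U_{\eps_\alpha}\geq1$. Therefore
\begin{equation}\label{inball}
u\geq\tfrac14\lambda A_\alpha\,U_{\eps_\alpha}(y_\alpha-e)\geq\tfrac14\lambda A_\alpha\quad\text{in }B_\alpha.
\end{equation}

\medskip
\noindent{\bf Case 2:} $x\in\Omega_j$ with $j\geq1$, and $x$ lies in none of the balls $B_\alpha$. By Lemma~\ref{layers}(iv) at stage $j-1$ and \eqref{tail},
$$u(x)=u_{j-1}(q)\big(1+O(\eta^2)\big)+L_j(x).$$
By Lemma~\ref{layers}(ii), the terms of $L_j(x)$ with $|y_\alpha(x)|\geq\Lambda/2$ add up to $O(\eta^2)u_{j-1}(q)$.

At most one index $\alpha\in I_j$ has $|y_\alpha(x)|<\Lambda/2$. If there is one, then $|q_\alpha-q|\leq\Lambda r_j$, so $A_\alpha=u_{j-1}(q)(1+O(\Lambda/M))$ by Lemma~\ref{layers}(iv). The point $y=y_\alpha(x)$ satisfies $t\geq-\sigma_0$ and $|y-e|\geq1/2$. Hence $W_\alpha(y)=-\zeta_0(y)+O(\eta)$ and $1-\zeta_0(y)\geq c_0/4$. Whether or not such an index exists, we conclude that
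$$u(x)\geq\big(\min\{1,c_0/4\}-C\eta\big)\,u_{j-1}(q),$$
and the constant in parentheses is positive for small $\eta$.

\medskip
\noindent{\bf Case 3:} $x\in\Omega_0$. By \eqref{tail} and \eqref{base},
$$|u(x)-u_0(x)|\leq C\,(r/d(x))^{1/4}\,u_0(x)\leq C\eta\,u_0(x),$$
so $u(x)\geq\frac12u_0(x)$.

\medskip
Thus $u>0$ in $\Omega$, and $u$ is smooth by elliptic regularity. By Cases 1--3 and Lemma~\ref{layers}(iii), we have $u\geq c(1+\theta)^j$ in $\Omega_j$, with $c>0$ independent of $j$. Since $d>M^{\frac12-j}r$ in $\Omega_j$, it follows, with another constant $c>0$, that
$$u\geq c\,d^{-\gamma},\qquad\gamma=\frac{\log(1+\theta)}{\log M}.$$
All the smallness conditions on $\eta$ involve only $n$, $m$ and $\Omega$, so $\gamma$ depends only on these. By \eqref{upper}, $|u-u_*|\leq C\kappa+o(1)$ on $\Omega'$, which is at most $\delta$ for small $\kappa$ and $r$.

Finally, the volume form of $u^{2/a}|dx|^2$ is $u^{n/a}dx$, and $(\lambda A_\alpha)^{n/a}=(\eps_\alpha/r_j)^n$. By \eqref{inball}, each ball $\{|y_\alpha-e|\leq\eps_\alpha\}$ has volume at least a positive constant depending only on $n$ and $m$. Every neighborhood of a boundary point contains infinitely many of these disjoint balls.
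\end{proof}

\begin{remark}\label{incomplete}
These metrics are not complete. By \eqref{upper}, outside the interiors of the balls $B_\alpha$ the length element $u^{1/a}|dx|$ is at most a constant times $d^{-\tau/a}|dx|$, and $\tau/a<1$. A short normal segment ending on $\partial\Omega$ meets at most one ball of each layer. Replacing each chord by an arc on the boundary of its ball gives a path of finite length to $\partial\Omega$.
\end{remark}

\subsection{Odd order and conclusion}

\begin{proof}[Proof of Theorem~\ref{main1}]
If $m$ is even, apply Theorem~\ref{main2} with $u_*=(1+|x|^2)^{-a}$.

Let $m$ be odd and suppose that $u$ solves \eqref{Q}, so that $\Delta^mu\leq0$. Choose $\rho_0>0$ and a positive function $\rho$ on $\Omega$, smooth up to the boundary, with $\rho=d$ on $\{d\leq\rho_0\}$ and $\rho>\rho_0$ elsewhere. For $0<\sigma<\rho_0$ let $\varphi=(\rho-\sigma)_+^{2m-1}$. Since $|\nabla\rho|=1$ near $\{d=\sigma\}$, in the sense of distributions we have
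$$\Delta^m\varphi=(2m-1)!\,\mathcal H^{n-1}|_{\{d=\sigma\}}+f_\sigma,$$
where $f_\sigma$ is supported in $\{\rho\geq\sigma\}$ and bounded independently of $\sigma$.

Put $I(\sigma)=\int_{\{d=\sigma\}}u\,d\mathcal H^{n-1}$. From $\int\varphi\,\Delta^mu\leq0$ and the coarea formula we get
$$I(\sigma)\leq C\int_{\{\rho>\rho_0\}}u+C\int_\sigma^{\rho_0}I(\sigma')\,d\sigma'.$$
By Gronwall's inequality, $I(\sigma)$ stays bounded as $\sigma\to0$. This contradicts $u\to\infty$ at $\partial\Omega$.
\end{proof}

\end{document}
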